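\documentclass[a4paper]{amsart}
\usepackage[hmargin=30mm, vmargin=25mm, includefoot]{geometry}
\usepackage{amssymb, mathtools, amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\bp}{o}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Conjugacy ratio for cocompact group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Consider a proper, cocompact, isometric action of a group $G$ on a geodesic metric space. We prove that the number of conjugacy classes meeting a ball in $G$, divided by the size of the ball, tends to zero unless $G$ is virtually abelian. No hypothesis is made on curvature or on growth. The case of Cayley graphs proves the conjugacy ratio conjecture of Ciobanu, Cox, and Martino for all finitely generated groups and all finite generating sets. The case of universal covers bounds the number of free homotopy classes of short loops in an arbitrary closed Riemannian manifold. We also give explicit rates of decay.
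\end{abstract}

\maketitle

\section{Introduction}

We compare two counting functions of a group $G$ acting properly and cocompactly on a geodesic metric space $X$ with basepoint $\bp$. The first is the size of the ball $B_r:=\{g\in G\mid d(\bp,g.\bp)\le r\}$. The second is the number $c(r)$ of conjugacy classes that meet $B_r$. When $X$ is the universal cover of a closed manifold, they measure volume in $X$ and the number of free homotopy classes of loops in $G\backslash X$, respectively.

For a finite group, the number of conjugacy classes divided by the order is the probability that two elements commute. If it exceeds $5/8$ then the group is abelian \cite{Gus73}, and if it is bounded below then the group is abelian up to a subgroup of bounded index and a normal subgroup of bounded order \cite{Neu89}. Our main result identifies the infinite groups for which the corresponding ratio stays away from zero:

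\begin{theorem}\label{maintheorem}
Let $G$ act properly and cocompactly by isometries on a geodesic metric space. Then the limit
\[\operatorname{cr}(G):=\lim_{r\to\infty}\frac{c(r)}{\#B_r}\]
exists and depends only on $G$. It is positive if and only if $G$ is virtually abelian.
\end{theorem}

For a word metric, the upper limit of $c(r)/\#B_r$ is known as the \emph{conjugacy ratio} \cite{Cox18,CCM19}. Ciobanu, Cox, and Martino \cite{CCM19} conjectured that it vanishes for every finitely generated group that is not virtually abelian. Theorem~\ref{maintheorem} proves this conjecture.

Ciobanu, Cox, and Martino verified their conjecture for hyperbolic groups, for residually finite groups with $\#B_{r+1}/\#B_r\to1$, and for standard generating sets of right-angled Artin groups and the lamplighter group. Tointon \cite{Toi20} treated the conjugacy ratio along F{\o}lner sequences without assuming residual finiteness. In negative curvature there are precise estimates for $c(r)$, which go back to Margulis \cite{Mar69}. These were developed for hyperbolic groups by Coornaert and Knieper \cite{CooKni02} and Antol\'in and Ciobanu \cite{AntCio17}, and for actions with strongly contracting elements by Gekhtman and Yang \cite{GekYan22}; see also \cite{CioGen25}. For recent counting results in arbitrary word metrics on acylindrically hyperbolic groups, see \cite{Cho25,DinYan26}. These works use almost invariance of balls, some form of hyperbolicity, or explicit normal forms. To our knowledge, the conjecture was open in general both for exponential and for intermediate growth.

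\begin{corollary}\label{cor}\leavevmode
\begin{enumerate}
\item The conjugacy ratio of a finitely generated group is a limit and does not depend on the finite generating set. It exceeds $5/8$ if and only if the group is abelian.\label{item:word}
\item Let $V$ be a closed connected Riemannian manifold. Let $P(r)$ be the number of free homotopy classes containing a loop of length at most $r$, and let $v(r)$ be the volume of the ball of radius $r$ about a fixed point of the universal cover. Then $P(r)/v(r)\to0$ if and only if $\pi_1(V)$ is not virtually abelian.\label{item:manifold}
\end{enumerate}
\end{corollary}

The proof is quantitative, and it examines only one radius at a time.

\begin{theorem}\label{rates}
Let $G$ act as in Theorem~\ref{maintheorem}, with the metric scaled so that every point is within distance $1$ of $G.\bp$.
\begin{enumerate}
\item There is a constant $C$, depending only on an upper bound for $\#B_3$, with the following property. If $r\ge t\ge C$ and every abelian subgroup of $G$ has index at least $t$, then:\label{item:uniform}
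\[\frac{c(r)}{\#B_r}\le C\,\frac{\log\log\log t}{\log\log t}\]
\item If $G$ has exponential growth then $c(r)/\#B_r=O(\log\log r/\log r)$.\label{item:exponential}
\end{enumerate}
\end{theorem}

Thus, if a $k$--generated group satisfies $c(r)\ge\epsilon\,\#B_r$ at a single radius $r\ge r_0(k,\epsilon)$, then it has an abelian subgroup whose index is bounded in terms of $k$ and $\epsilon$.

Our strategy resembles Arzhantseva and Cashen's proof of the strict lower bound on cogrowth \cite{ArzCas20}. They show that a conjugacy class is small compared with its normal closure by placing many copies of the former in the latter. The natural map is not injective, so they measure the failure of injectivity and discard the elements responsible for it. We work with a set of conjugacy class representatives, in three steps.
\begin{enumerate}
\item Cyclic permutations of a geodesic give conjugates of about the same length. This is the classical source of upper bounds on $c(r)$, and it disposes of the classes with many distinct cyclic permutations.
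\item Each remaining class has a representative $z$ that lies in the center $Z$ of one of boundedly many subgroups $H$, and whose path visits $H$ with positive frequency.
\item Since $z$ is central in $H$, deleting a segment $u$ between two such visits shows that $zu^{-1}$ is essentially no longer than $z$. Varying $u$ spreads copies of the set of representatives over many cosets of $Z$, without leaving a slightly larger ball.
\end{enumerate}

The difficulty is in step (3). The element $zu^{-1}$ determines $u$ only modulo $Z$, and the resulting ambiguity can outweigh the number of cosets gained. In \cite{ArzCas20} copies are kept apart by strong contraction, which we do not have. We use repetition instead. Some segment $u$ occurs many times in $z$, and the length saved by deleting one occurrence pays for exchanging other occurrences with short elements of $uZ$. After a controlled set is discarded, an inequality of Pl\"unnecke type shows that the ambiguity costs only a constant factor.

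Cocompactness cannot be omitted. Let $\mathbb{Z}$ act parabolically on the plane of constant curvature $-16$, let $F_2$ act on its Cayley tree, and let $G=\mathbb{Z}\times F_2$ act on the $\ell^1$--product. The number of elements of $\mathbb{Z}$ in $B_r$ is comparable to $\exp(2r)$. Since $\exp(2)>3$, so is $\#B_r$. Hence a positive proportion of $B_r$ is central.

\section{Preliminaries}

Let $G$ act by isometries on a based geodesic metric space $(X,d,\bp)$, and put $|g|:=d(\bp,g.\bp)$. We assume that each $B_r$ is finite and, after rescaling, that every point of $X$ is within distance $1$ of $G.\bp$. Set $S:=B_3$, and fix an integer $s\ge\max\{2,\#S\}$.

We write $[g]$ for the conjugacy class of $g$ and $Z(H)$ for the center of $H$. For a subset $\Psi$ of a group, $\Psi^i$ is the set of products of $i$ elements of $\Psi$, with $\Psi^0:=\{1\}$.

\subsection{Growth}
The set $S$ is symmetric and contains $1$. Approximating points of a geodesic by orbit points gives $B_n\subset S^n$ for integers $n\ge1$, and $B_{r+r'}\subset B_rB_{r'+2}$ for $r\ge1$ and $r'\ge0$. So $S$ generates $G$, and for integers $n\ge1$ and real $r\ge1$:
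\begin{equation}\label{eq:growth}
\#B_n\le s^n\quad\text{ and }\quad\#B_{r+n}\le s^n\,\#B_r
\end{equation}
In particular, it suffices to prove Theorem~\ref{rates} for integer radii. By Fekete's lemma the \emph{growth rate} $\delta:=\lim_{r\to\infty}\frac1r\log\#B_r$ exists. It is positive exactly when $G$ has exponential growth.

If $G$ acts transitively on a set $\Omega$ then the sets $\omega S^m$, for $\omega\in\Omega$, increase strictly with $m$ until they fill $\Omega$. Therefore:
\begin{equation}\label{eq:orbit}
\#(\omega S^m)\ge\min\{m+1,\#\Omega\}
\end{equation}

\subsection{Tracks}
A \emph{track of length $n$} for $z\in G$ is a sequence $p_0=1,p_1,\dots,p_n=z$ whose \emph{steps} $p_{i-1}^{-1}p_i$ belong to $S$, and which satisfies:
\begin{equation}\label{eq:track}
|p_a^{-1}p_b|\le b-a+4\quad\text{ for all }0\le a\le b\le n
\end{equation}
A \emph{visit} of the track to a subgroup $H$ is an index $0\le i<n$ with $p_i\in H$.

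\begin{lemma}\label{dichotomy}
For every integer $M\ge1$ there is a family $\mathcal{H}_M$ of at most $(M+1)^{sM}$ pairs $(H,R)$ with the following properties. In each pair, $H$ is a subgroup of $G$, and $R\ni1$ is a set of at most $M$ elements in distinct right cosets of $H$. For every integer $n\ge1$ and every $g\in B_n$, one of the following holds:
\begin{enumerate}
\item $\#([g]\cap B_{n+4})>M$.
\item For some $(H,R)\in\mathcal{H}_M$ there is an element of $[g]\cap Z(H)$ with a track of length $n$ that is contained in $HR$ and makes at least $n/M$ visits to $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\gamma\colon[0,n]\to X$ be a $1$--Lipschitz path from $\bp$ to $g.\bp$. Choose $q_0=1,q_1,\dots,q_n=g$ with $d(q_i.\bp,\gamma(i))\le1$. Then $|q_a^{-1}q_b|\le b-a+2$ for $0\le a\le b\le n$. Extend the sequence by $q_{i+n}:=gq_i$. Splitting at a multiple of $n$ gives $|q_a^{-1}q_b|\le b-a+4$ whenever $0\le b-a\le n$.

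The conjugates $g_i:=q_i^{-1}gq_i=q_i^{-1}q_{i+n}$ form an $n$--periodic sequence in $B_{n+4}$. If (1) fails then they take at most $M$ values, so some value $z=g_a$ is taken at least $n/M$ times per period. The sequence $p_i:=q_a^{-1}q_{a+i}$, for $0\le i\le n$, is a track for $z$, and $p_i^{-1}zp_i=g_{a+i}$.

Form a connected graph whose vertices are the values of the $g_i$, with an edge labeled $p_{i-1}^{-1}p_i$ from $g_{a+i-1}$ to $g_{a+i}$ for each $i$, repeated edges being identified. An edge labeled $\sigma$ that starts at $v$ ends at $\sigma^{-1}v\sigma$. Number the vertices so that $z$ comes first. The numbered graph is encoded by a partial function $\{1,\dots,M\}\times S\to\{1,\dots,M\}$, so at most $(M+1)^{sM}$ numbered graphs arise as $g$ and $n$ vary.

The label of an edge path is the product in $G$ of the labels of its edges, inverted for edges crossed backwards. For each numbered graph that arises, let $H$ be the group of labels of closed paths at the first vertex. Choose a path from the first vertex to each vertex, taking the empty path to the first vertex itself, and let $R$ be the set of their labels. This defines $\mathcal{H}_M$.

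A path from $z$ with label $x$ ends at $x^{-1}zx$. It follows that $H$ centralizes $z$, that the elements of $R$ lie in distinct right cosets of $H$, and that $p_i\in HR$ for all $i$. Moreover, $p_i\in H$ whenever $g_{a+i}=z$. This gives the required visits, and $i=n$ gives $z\in H$.
\end{proof}

\subsection{Product sets}
We need a large subset version of Pl\"unnecke's inequality \cite{Plu70}. Statements of this kind are familiar in additive combinatorics. The proof below uses Petridis's method of a subset of minimal expansion \cite{Pet12}.

\begin{lemma}\label{plunnecke}
Let $U$ and $\Psi$ be finite nonempty subsets of an abelian group, let $k\ge1$ be an integer, and let $\alpha\ge1$. There is a subset $W\subset U$ such that:
\[\#W\le\alpha^{-k}\,\#(U\Psi^k)\quad\text{ and }\quad\#\big((U-W)\Psi^{k+1}\big)\le\alpha\,\#(U\Psi^k)\]
\end{lemma}
\begin{proof}
Let $V$ be a subset of $U\Psi^k$ of greatest cardinality subject to $\#(V\Psi)\le\alpha\,\#V$. The empty set is allowed. For $0\le i\le k$, define:
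\[W_i:=\{y\in U\Psi^i\mid y\Psi^{k-i}\not\subset V\}\]
Take $W:=W_0$. Then $(U-W)\Psi^{k+1}\subset V\Psi$, which gives the second inequality. For the first, it is enough to show that $\#W_{i+1}\ge\alpha\,\#W_i$ for each $i<k$.

Suppose this fails for some $i$. For $E\subset W_i$ put $\partial E:=E\Psi\cap W_{i+1}$. Choose a nonempty $E\subset W_i$ minimizing $\beta:=\#\partial E/\#E$, so that $\beta<\alpha$. Choose $\psi\in\Psi^{k-i}$ with $E\psi\not\subset V$, and set $E_0:=\{x\in E\mid x\psi\in V\}$. The set $V':=V\cup E\psi$ is contained in $U\Psi^k$, and:
\[\#V'=\#V+\#E-\#E_0>\#V\]

An element of $V'\Psi-V\Psi$ has the form $y\psi$ with $y\in E\Psi$. If $y\notin W_{i+1}$ then $y\Psi^{k-i-1}\subset V$, so $y\psi\in V\Psi$. If $y\in E_0\Psi$ then again $y\psi\in V\Psi$. Both are excluded, so $y\in\partial E-\partial E_0$. Minimality of $\beta$ gives $\#\partial E_0\ge\beta\,\#E_0$, and hence:
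\[\#(V'\Psi)\le\alpha\,\#V+\beta(\#E-\#E_0)\le\alpha\,\#V'\]
This contradicts the choice of $V$.
\end{proof}

\subsection{Virtually abelian groups}
This is the easy case of Theorem~\ref{maintheorem}; compare \cite{CCM19,Toi20}. We include the computation because we allow general actions.

\begin{lemma}\label{abelian}
Suppose $A\cong\mathbb{Z}^d$ is a normal subgroup of finite index in $G$. Let $T$ be a transversal for $A$ in its centralizer $C_G(A)$. Then:
\[\lim_{r\to\infty}\frac{c(r)}{\#B_r}=\frac{\#\{(x,y)\in T\times T\mid xy=yx\}}{[G:A]^2}\]
This number is positive, and it is at most $5/8$ unless $G$ is abelian.
\end{lemma}
\begin{proof}
For $d=0$ this is the case of finite groups \cite{Gus73}, so suppose $d\ge1$. The restriction of $|\cdot|$ to $A$ is asymptotic to a norm on $\mathbb{R}^d$, the stable norm \cite[Section~8.5]{BBI01}. Thus there is a constant $\nu>0$ such that each coset of $A$ has $(\nu+o(1))r^d$ elements in $B_r$.

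We have $c(r)=\sum_{g\in B_r}1/\#([g]\cap B_r)$. If $g\in B_{r-6m}$ then its conjugates by elements of $S^m$ lie in $B_r$, so, by \eqref{eq:orbit}, its term differs from $1/\#[g]$ by at most $1/(m+1)$. Since $\#B_{r-6m}/\#B_r\to1$ for every $m$, it suffices to compute the limit of the average of $1/\#[g]$ over $B_r$.

If $g\notin C_G(A)$ then $C_A(g)$ is the fixed subgroup of a nontrivial automorphism of $\mathbb{Z}^d$. It has rank less than $d$, so $[g]$ is infinite and $g$ contributes zero. Now consider $xa$ with $x\in T$ and $a\in A$. Its centralizer is a union of cosets of $A$. For $g\notin C_G(A)$, the elements $a$ for which $xa$ commutes with $g$ lie in one coset of $C_A(g)$. So, with $O(r^{d-1})$ exceptions in $B_r$, the centralizer of $xa$ is the union of the cosets $yA$ for which $y\in T$ commutes with $x$. The formula follows.

If $C_G(A)\ne G$ then the limit is at most $1/4$. If $A$ is central and $G$ is not abelian, then $Z(G)$ has index at least $4$ and the centralizer of a non-central element has index at least $2$. The limit is then at most $\frac14+\frac34\cdot\frac12=\frac58$.
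\end{proof}

\section{Spreading copies of a central set over the cosets of $Z$}

The following estimate handles the second alternative of Lemma~\ref{dichotomy}.

\begin{proposition}\label{main}
Let $L$, $M$, and $n$ be positive integers, let $H$ be a subgroup of $G$, and let $Z:=Z(H)$. Let $Y$ be the set of elements of $Z$ that have a track of length $n$ making at least $n/M$ visits to $H$. If $n$ and $[G:Z]$ are both at least $(2s)^{30ML}$, then:
\[\#Y\le\frac{3s^{55}}{L}\,\#B_n\]
\end{proposition}

We first explain why it implies the main theorem.

\begin{proof}[Proof of Theorem~\ref{rates}\,\eqref{item:uniform}]
Given $M$, set $L:=M(M+1)^{sM}$. Suppose that $n$ and the index of every abelian subgroup of $G$ are at least $(2s)^{30ML}$. At most $\#B_{n+4}/M$ conjugacy classes satisfy the first alternative of Lemma~\ref{dichotomy}. Every other class that meets $B_n$ has a representative in the set $Y$ of Proposition~\ref{main} for one of at most $(M+1)^{sM}$ subgroups $H$. Using \eqref{eq:growth}:
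\[\frac{c(n)}{\#B_n}\le\frac{s^4}{M}+(M+1)^{sM}\,\frac{3s^{55}}{L}\le\frac{4s^{55}}{M}\]
Take $M:=\lfloor\log\log t/(2s\log\log\log t)\rfloor$. When $t$ is large in terms of $s$ we have $(M+1)^{sM}\le\sqrt{\log t}$, and therefore $(2s)^{30ML}\le t$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{maintheorem} and Corollary~\ref{cor}]
If $G$ is not virtually abelian, apply Theorem~\ref{rates}\,\eqref{item:uniform} with $t=r$. Otherwise apply Lemma~\ref{abelian}, whose formula does not involve the action. This proves the theorem. Taking $X$ to be a Cayley graph proves Corollary~\ref{cor}\,\eqref{item:word}.

For Corollary~\ref{cor}\,\eqref{item:manifold}, scale $V$ to have diameter at most $1$, and let $\pi_1(V)$ act on the universal cover. Then $c(r)\le P(r)\le c(r+2)$ and $\#B_{r-1}\le v(r)/\operatorname{vol}(V)\le\#B_{r+1}$. The claim follows from the theorem and \eqref{eq:growth}.
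\end{proof}

We turn to the proof of Proposition~\ref{main}, beginning with an outline. We first remove from $Y$ the elements whose track often repeats a segment that could be shortened modulo $Z$. Lemma~\ref{slack} shows that there are few of these, because a central translation carries them deep into the ball. This is the only place where the index of $Z$ is used. For the remaining elements the repeated segments make progress modulo $Z$, and Lemma~\ref{manycosets} finds such segments in $L$ different cosets. The central estimate is Lemma~\ref{onecoset}: the elements that repeat a segment from a given coset $q$ are, up to a constant factor, no more numerous than the elements of $q^{-1}$ in a slightly larger ball. Since distinct cosets are disjoint, that ball has room for $L$ copies of what remains of $Y$, up to the same factor.

\medskip

Fix the following integers:
\[J:=10ML,\qquad N:=Ls^J,\qquad K:=3N+4\]
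They satisfy $J\le K\le Js^J\le(2s)^J$. By hypothesis, $n\ge(2s)^{3J}$ and $[G:Z]>N$. For a coset $q\in H/Z$, put $\|q\|:=\min\{|u|\mid u\in q\}$.

For each $z\in Y$ fix a track $(p_i)$ as in the definition of $Y$. For $u\in H$ and an integer $j\ge1$, say that the pair $(u,j)$ \emph{occurs} on the interval $[a,a+j]\subset[0,n]$ if $p_a\in H$ and $p_{a+j}=p_au$. In this case $u\in S^j$ and $|u|\le j+4$. If $(u,j)$ occurs on $m$ disjoint intervals, then applying \eqref{eq:track} to the $m+1$ complementary intervals gives $x_0,\dots,x_m\in H$ such that:
\begin{equation}\label{eq:factor}
z=x_0ux_1u\cdots ux_m\quad\text{ and }\quad\sum_{i=0}^m|x_i|\le n-mj+4(m+1)
\end{equation}

Call $(u,j)$ \emph{frequent} in $z$ if $j\le J$ and the pair occurs on $K$ disjoint intervals. Let $Y'$ be the set of $z\in Y$ in which some pair $(u,j)$ with $j\ge\|uZ\|+5$ is frequent. Set $Y_1:=Y-Y'$.

\begin{lemma}\label{slack}
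$\#Y'\le\#B_n/L$.
\end{lemma}
\begin{proof}
For each $u\in H\cap S^J$ choose $\zeta_u\in Z$ with $|u\zeta_u|=\|uZ\|$. Suppose that $(u,j)$ is frequent in $z$ and that $j\ge\|uZ\|+5$. Take $m=K$ in \eqref{eq:factor} and replace every $u$ by $u\zeta_u$. Since $\zeta_u$ is central in $H$, this gives:
\[|z\zeta_u^K|\le n-Kj+4(K+1)+K(j-5)=n-3N\]
Hence $Y'$ is covered by at most $s^J$ translates of $Z\cap B_{n-3N}$.

By \eqref{eq:orbit}, the set $S^N\subset B_{3N}$ meets at least $N+1$ right cosets of $Z$. Thus $B_n$ contains $N+1$ disjoint translates of $Z\cap B_{n-3N}$, and $\#Y'\le s^J\,\#B_n/(N+1)\le\#B_n/L$.
\end{proof}

For $q\in H/Z$, let $Y_1(q)$ be the set of $z\in Y_1$ in which some pair $(u,j)$ with $u\in q$ is frequent.

\begin{lemma}\label{manycosets}
Every $z\in Y_1$ belongs to $Y_1(q)$ for at least $L$ cosets $q$.
\end{lemma}
\begin{proof}
Divide $\{0,\dots,n-1\}$ into $\lfloor n/J\rfloor$ windows of $J$ consecutive indices, leaving fewer than $J$ indices over. Call a window \emph{full} if it contains at least $5L+1$ visits to $H$. The windows that are not full contain at most $5Ln/J=n/(2M)$ visits altogether. Since $2MJ\le2^J$, the number of full windows is at least:
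\[\frac{n}{2MJ}-1\ge\frac{(2s)^{3J}}{2^J}-1\ge(2s)^{2J}\ge K(2s)^J\]

The \emph{pattern} of a window records, for each index $i$ in it, the step $p_i^{-1}p_{i+1}$ and whether $i$ is a visit. There are at most $(2s)^J$ patterns, so some $K$ full windows have the same pattern. In one of them choose visits $a_0<a_1<\dots<a_L$ with consecutive differences at least $5$. For all $i<i'$ the pair $(p_{a_i}^{-1}p_{a_{i'}},\,a_{i'}-a_i)$ occurs in each of these $K$ windows, so it is frequent.

If $p_{a_i}^{-1}p_{a_{i'}}$ belonged to $Z$, its coset would have norm $0$, and we would have $z\in Y'$. So the cosets $q_i:=p_{a_0}^{-1}p_{a_i}Z$, for $1\le i\le L$, are distinct, and $z\in Y_1(q_i)$ for each of them.
\end{proof}

\begin{lemma}\label{onecoset}
For every $q\in H/Z$ we have $\#Y_1(q)\le2s^{26}\,\#(q^{-1}\cap B_{n+29})$.
\end{lemma}
\begin{proof}
We may assume that $Y_1(q)$ is nonempty. Put $\ell:=\|q\|$ and $k:=\lfloor\ell/17\rfloor+1$. Then $\ell\le J+4$, so $k+1\le J\le K$. Fix $\tau\in q$, and define:
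\[\Psi:=\{\psi\in Z\mid|\tau\psi|\le\ell+9\}\]
Since $\ell<17k$, \eqref{eq:growth} gives:
\begin{equation}\label{eq:psi}
\#\Psi\le s^{17k+9}\le s^{26k}
\end{equation}

For each $z\in Y_1(q)$ choose a frequent pair $(u,j)$ with $u\in q$, and write $u=\tau\zeta_z$. Since $z\notin Y'$, we have $\ell\le|u|\le j+4<\ell+9$. Thus $\zeta_z\in\Psi$ and $j\ge\ell-4$. Define:
\[\phi(z):=z\zeta_z^{-(k+1)}\in Z\quad\text{ and }\quad U:=\phi(Y_1(q))\]
We claim that:
\begin{equation}\label{eq:inclusion}
U\Psi^k\tau^{-1}\subset q^{-1}\cap B_{n+29}
\end{equation}

The left side is contained in $Z\tau^{-1}=q^{-1}$, so we only need to estimate norms. By \eqref{eq:factor} with $m=k+1$, we have $\phi(z)=x_0\tau x_1\tau\cdots x_k\tau x_{k+1}$. This element is central in $H$, so conjugating by $x_{k+1}$ does not change it:
\[\phi(z)=x_{k+1}x_0\tau x_1\tau\cdots x_k\tau\]
Therefore, for any $\psi_1,\dots,\psi_k\in\Psi$:
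\[\phi(z)\psi_1\cdots\psi_k\tau^{-1}=x_{k+1}x_0(\tau\psi_1)x_1\cdots(\tau\psi_k)x_k\]
The norm of this element is at most:
\begin{align*}
n-(k+1)j+4(k+2)+k(\ell+9)&\le n-(k+1)(\ell-4)+4(k+2)+k(\ell+9)\\
&=n-\ell+17k+12\\
&\le n+29
\end{align*}
This proves \eqref{eq:inclusion}. Writing $b:=\#(q^{-1}\cap B_{n+29})$, we obtain $\#(U\Psi^k)\le b$.

Apply Lemma~\ref{plunnecke} in the abelian group $Z$ with $\alpha:=s^{26}$, and let $W\subset U$ be the resulting set. An element $z$ is determined by $\phi(z)$ and $\zeta_z$. By \eqref{eq:psi}, the number of $z$ with $\phi(z)\in W$ is therefore at most:
\[\#W\cdot\#\Psi\le s^{-26k}\,b\,s^{26k}=b\]
Discard these elements. Every other element $z=\phi(z)\zeta_z^{k+1}$ of $Y_1(q)$ lies in $(U-W)\Psi^{k+1}$, which has at most $s^{26}b$ elements. Hence $\#Y_1(q)\le(s^{26}+1)b$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{main}]
The sets $q^{-1}$, for $q\in H/Z$, are pairwise disjoint. By Lemma~\ref{manycosets}, Lemma~\ref{onecoset}, and \eqref{eq:growth}:
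\[L\,\#Y_1\le\sum_{q\in H/Z}\#Y_1(q)\le2s^{26}\,\#B_{n+29}\le2s^{55}\,\#B_n\]
Add the bound on $\#Y'$ from Lemma~\ref{slack}.
\end{proof}

\section{More copies from exponential growth}

Suppose now that $\delta>0$. In this case the number of cosets can be taken to be a power of $n$. Throughout this section the terms $o(\cdot)$ refer to $n\to\infty$ and depend only on the action.

\begin{proposition}\label{expmain}
Let $H$ be a subgroup of $G$, and let $Z:=Z(H)$. Let $R\ni1$ be a set of at most $\log n$ elements in distinct right cosets of $H$. Let $Y$ be the set of elements of $Z$ that have a track of length $n$ contained in $HR$. Then $\#Y\le n^{-1/4+o(1)}\,\#B_n$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{rates}\,\eqref{item:exponential}]
Take $M:=\lfloor\log n/(8s\log\log n)\rfloor$, so that $(M+1)^{sM}\le n^{1/8}$ for large $n$. Lemma~\ref{dichotomy} and Proposition~\ref{expmain} give $c(n)/\#B_n\le s^4/M+n^{-1/8+o(1)}$.
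\end{proof}

To prove the proposition, take $n$ large and set $j:=\lfloor\log n/(2\delta)\rfloor$ and $m:=\lfloor n/j\rfloor$. A \emph{block} is a triple $\beta=(\rho,u,\rho')\in R\times B_{j+4}\times R$ such that $h(\beta):=\rho u\rho'^{-1}$ belongs to $H$. The set $\mathcal{B}$ of blocks satisfies:
\begin{equation}\label{eq:blocks}
\#\mathcal{B}\le(\log n)^2\,\#B_{j+4}=n^{1/2+o(1)}
\end{equation}
Partition $\mathcal{B}$ into \emph{types} according to the value of $(\rho,\,h(\beta)Z,\,\rho')$.

For each $z\in Y$ fix a track $(p_i)$ in $HR$, and define $\rho_i\in R$ by $p_i\in H\rho_i$. The \emph{blocks of $z$} are:
\[\beta_i:=\big(\rho_{(i-1)j},\ p_{(i-1)j}^{-1}p_{ij},\ \rho_{ij}\big)\quad\text{ for }1\le i\le m\]
Let $Y'$ be the set of $z\in Y$ whose blocks have fewer than $n^{3/8}$ different types.

\begin{lemma}\label{fewtypes}
$\#Y'\le\exp(3\delta n/4+o(n))$.
\end{lemma}
\begin{proof}
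The product of the $h(\beta_i)$ telescopes, so $z=h(\beta_1)\cdots h(\beta_m)\rho_{mj}w$ with $w:=p_{mj}^{-1}z\in B_{j+4}$. Blocks of the same type have values of $h$ that differ by a central element of $H$, and central factors can be collected at the end of the product. Hence $z$ is determined by the sequence of types of its blocks, the number of times each block appears, and $w$. Choosing first the set of types that appear, we get:
\[\#Y'\le2^{\#\mathcal{B}}\cdot n^{3m/8}\cdot(n+1)^{\#\mathcal{B}}\cdot\#B_{j+4}\]
The second factor is $\exp(3\delta n/4+o(n))$. The others are $\exp(o(n))$, by \eqref{eq:blocks}.
\end{proof}

\begin{lemma}\label{manytypes}
$\#(Y-Y')\le n^{-1/4+o(1)}\,\#B_n$.
\end{lemma}
\begin{proof}
For a block $\beta=(\rho,u,\rho')$, let $Y(\beta)$ be the set of $z\in Y$ having $\beta$ as one of their blocks. Suppose it comes from the interval $[a,a+j]$ of the track of $z$. Since $p_a\in H\rho$ and $z$ is central in $H$:
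\[\rho'^{-1}h(\beta)^{-1}z\rho=u^{-1}\rho^{-1}z\rho=u^{-1}p_a^{-1}zp_a=(p_{a+j}^{-1}z)\,p_a\]
By \eqref{eq:track} this element lies in $B_{n+8}$. So $Y(\beta)$ injects into $B_{n+8}\cap\rho'^{-1}h(\beta)^{-1}Z\rho$. This set depends only on the type of $\beta$, and distinct types with the same $\rho$ and $\rho'$ give disjoint sets. Averaging within each type $\kappa$ and summing over the types:
\begin{equation}\label{eq:types}
\sum_{\kappa}\frac{1}{\#\kappa}\sum_{\beta\in\kappa}\#Y(\beta)\le(\#R)^2\,\#B_{n+8}\le s^8(\log n)^2\,\#B_n
\end{equation}

Let $z\in Y-Y'$, and let $\kappa_1,\dots,\kappa_e$ be the distinct types of its blocks, so that $e\ge n^{3/8}$. By the Cauchy--Schwarz inequality and \eqref{eq:blocks}, the contribution of $z$ to the left side of \eqref{eq:types} is at least:
\[\sum_{i=1}^e\frac{1}{\#\kappa_i}\ge\frac{e^2}{\#\mathcal{B}}\ge n^{1/4-o(1)}\qedhere\]
\end{proof}

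\begin{proof}[Proof of Proposition~\ref{expmain}]
Since $\#B_n=\exp(\delta n+o(n))$, Lemma~\ref{fewtypes} shows that $\#Y'/\#B_n$ decays exponentially. Combine this with Lemma~\ref{manytypes}.
\end{proof}

\section{Questions}

\begin{question}
Is $c(r)/\#B_r=O(1/r)$ for every proper cocompact action of a group that is not virtually abelian?
\end{question}
This is the rate for non-elementary hyperbolic groups \cite{CooKni02,AntCio17}, so no better general bound is possible. For groups of exponential growth, the main loss in our argument comes from treating the members of $\mathcal{H}_M$ separately.

\medskip

For finite groups the conjugacy ratio equals the commuting probability. Antol\'in, Martino, and Ventura \cite{AMV17} conjectured a positive answer to the following question for word metrics.

\begin{question}
If $G$ is not virtually abelian, does the proportion of commuting pairs in $B_r\times B_r$ tend to zero?
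\end{question}
Theorem~\ref{maintheorem} does not answer this. One would have to show, in particular, that an abelian normal subgroup of infinite index has density zero. Lemma~\ref{onecoset} requires the exchanged factors to commute with the rest of the track, so it does not apply to such a subgroup in general.

\end{document}
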